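# A linear formula for the position of reaction–diffusion fronts, and the classification of fronts

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $u_t=\Delta u^m+f(u)$ in $\mathbb R^N$, for $m>1$ with monostable, combustion or bistable $f$, and for $m=1$ with bistable $f$. We prove that the front issued from an arbitrary set $E$ reaches $x$ at time $-(\lambda c)^{-1}\log\phi_E(x)+O(1)$, where $\phi_E$ is the potential of $E$ for the linear operator $\lambda^2-\Delta$. The error is uniform in $x$ and $E$, so the formula survives collisions and focusing. We then show that entire solutions with a transition layer of bounded width are in bijection with the nonzero finite positive measures on the sphere. For $m=1$ this classifies all bistable transition fronts in every dimension. As applications, we prove the porous medium case of a conjecture of Du, Gárriz and Quirós and the bistable case of a conjecture of Hamel and Rossi. We also locate the layer in the singular limit of Alfaro and Hilhorst to within $O(\varepsilon)$, past singularities of the limit interface.

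## 1. Introduction

### Setting

Consider
$$u_t=\Delta u^m+f(u),\qquad x\in\mathbb R^N,\quad N\ge2,\quad m\ge1.\tag{1}$$
We assume $f\in C^1([0,\infty))$, $f(0)=f(1)=0$, $f'(1)<0$ and, for some $a\in[0,1)$,
$$f\le0\text{ on }[0,a],\quad f>0\text{ on }(a,1),\quad f<0\text{ on }(1,\infty),\quad \int_0^1s^{m-1}f(s)\,ds>0.$$
We call $f$ *bistable* if also $f'(0)<0$ and $f<0$ on $(0,a)$. **When $m=1$ we assume that $f$ is bistable.**

There is a wave $U(x\cdot e-ct)$ with $c>0$, $U(-\infty)=1$, $U'<0$ on $(-\infty,\omega)$ and $U(\omega)=0$. If $m=1$, then $\omega=+\infty$ and we take $U(0)=1/2$. If $m>1$, we take $\omega=0$; then $U=0$ on $[0,\infty)$ and $(U^{m-1})'(0^-)=-\frac{m-1}mc$. Every monotone profile from $1$ to $0$ with speed $c$ is a translate of $U$ [FM, DGQ].

A datum *spreads* if its solution tends to $1$ locally uniformly. For example, $\theta\mathbf 1_{B_r}$ spreads if $\theta>a$ and $r$ is large.

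### Previous results

*Singular limit.* Alfaro and Hilhorst [AH] studied $u_t=\varepsilon\Delta u^m+\varepsilon^{-1}f(u)$ for bistable $f$ and $m\ge2$, while the limit interface is smooth. They locate the layer up to $O(\varepsilon|\log\varepsilon|)$ from the inside and $o(1)$ from the outside.

*Bounded initial sets.* For $m=1$, solutions converge to the wave with a logarithmic delay and a direction-dependent shift [U, RR2]. For $m>1$, convergence is known for radial solutions, and nonradial ones are located up to $O(1)$ [DQZ, DGQ]. Convergence with a Lipschitz shift is conjectured in [DGQ].

*General initial sets.* For $m=1$, level sets were located up to $o(t)$; see [HR2]. Sharper results concern special geometries, such as perturbed planes [RR1, MN, RW]. Hamel and Rossi [HR1] proved asymptotic one-dimensional symmetry for KPP reactions and a class of initial sets containing the convex ones. They conjectured it for other reactions.

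*Entire solutions.* For $m=1$, known transition fronts in the sense of [BH] include V-shaped and conical fronts [HMR], fronts built from pyramids and convex bodies [T], and fronts of changing shape [H, GW]. Classifications were known for fronts trapped between planar waves [BH], for two-dimensional travelling fronts with Lipschitz level sets [HMR], and for fronts with finitely many facets [GW]. Blow-down limits are studied in [W]. For concave KPP reactions, Guo, Wang and Zhou [GWZ] recently proved the Hamel–Nadirashvili classification conjecture. Their proof uses concavity and the linearization at $u=0$, which do not govern the equations considered here.

### New results

Put
$$A=mU^{m-1},\qquad \rho(z)=\big((U^m)'(z)\big)^2\exp\int_{-1}^z\frac cA,\qquad \lambda=\frac c2\,\frac{\int_{-\infty}^\omega\rho/A}{\int_{-\infty}^\omega\rho}.$$
Thus $\lambda=c/2$ if $m=1$. Let $G$ be the decaying fundamental solution of $\lambda^2-\Delta$. For a nonempty set $E\subset\mathbb R^N$ define
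$$w_E(x)=-\frac1\lambda\log\int_{E+B_1}G(x-y)\,dy .$$

**Theorem 1 (position of the front).** *Fix a bounded spreading datum $\underline u_0\ge0$ and $M,\eta>0$. There is a constant $C$ such that the following holds for every nonempty $E\subset\mathbb R^N$. If*
$$\underline u_0(\cdot-y)\le u(\cdot,0)\le M\mathbf 1_{E+B_M}\qquad\text{for all }y\in E,$$
*then, for all $x$ and all $t\ge C$,*
$$|u(x,t)-1|\le\eta\ \text{ if }ct\ge w_E(x)+C,\qquad u(x,t)\le\eta\ \text{ if }ct\le w_E(x)-C.\tag{2}$$
*If $m>1$, then $u=0$ in the second region. If $f$ is bistable, (2) remains true when a fixed $\theta'\in(0,a)$ is added to the upper bound on $u(\cdot,0)$.*

A *front* is a solution $0\le u\le1$ on $\mathbb R^N\times\mathbb R$, other than $0$ and $1$, of bounded width (cf. [Z]). This means that for each $\eta\in(0,\frac12)$ there is $M$ with
$$\{u(\cdot,t)>\eta\}\subset\{u(\cdot,t)>1-\eta\}+B_M\qquad\text{for all }t .$$
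If $f$ is not bistable, we require this with $\{u(\cdot,t)>0\}$ on the left. Every bistable transition front is a front.

Let $\mathcal M$ be the set of nonzero finite positive measures on $S^{N-1}$, and put
$$w_\mu(x)=-\frac1\lambda\log\int_{S^{N-1}}e^{-\lambda x\cdot e}\,d\mu(e).$$

**Theorem 2 (classification).** *For each $\mu\in\mathcal M$ there is a unique entire solution $0\le u_\mu\le1$ with these two properties:*

1. *For every $\eta>0$ there is $C$ such that (2) holds with $w_\mu$ for all $t\in\mathbb R$, with $u_\mu=0$ in the second region if $m>1$.*
2. *$\sup_t|u_\mu(x,t)-U(w_\mu(x)-ct)|\to0$ as $|\nabla w_\mu(x)|\to1$.*

*Both properties are uniform in $\mu$. The map $\mu\mapsto u_\mu$ is a homeomorphism from $\mathcal M$ (weak convergence) onto the set of all fronts (locally uniform convergence). Every front is nondecreasing in $t$. The front $u_\mu$ is a function of $x-Vt$ if and only if $V\cdot e=c$ on $\operatorname{supp}\mu$.*

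The condition of Hamel and Rossi on a set $E$ is
$$\limsup_{\operatorname{dist}(x,E)\to\infty}\ \sup_{\xi,\,y}\ \frac{x-\xi}{|x-\xi|}\cdot\frac{y-\xi}{|y-\xi|}\le0,\tag{O}$$
where $\xi$ ranges over the points of $\overline E$ nearest to $x$, and $y\in E\setminus\{\xi\}$. It holds for sets at finite Hausdorff distance from a convex set [HR1].

**Theorem 3 (large time).**

(i) *Let $u$ be as in Theorem 1. Every limit of $u(x_n+\cdot,t_n+\cdot)$ with $t_n\to\infty$ is $0$, $1$, or some $u_\mu$. Under (O), it is $0$, $1$, or a planar wave $U(x\cdot e-ct+b)$.*

(ii) *If $u(\cdot,0)$ is bounded, compactly supported and spreads, there is a Lipschitz function $s$ on $S^{N-1}$ such that*
$$\sup_{x\ne0}\Big|u(x,t)-U\Big(|x|-ct+\tfrac{N-1}{2\lambda}\log t+s\big(\tfrac x{|x|}\big)\Big)\Big|\to0\quad\text{as }t\to\infty.$$
*If $m>1$, the argument of $U$ tends to $0$ uniformly on the free boundary.*

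Finally, consider the problem of [AH], with any $m>1$:
$$u^\varepsilon_t=\varepsilon\Delta (u^\varepsilon)^m+\varepsilon^{-1}f(u^\varepsilon)\ \text{ in }\Omega,\qquad\partial_\nu (u^\varepsilon)^m=0\ \text{ on }\partial\Omega,\qquad u^\varepsilon(\cdot,0)=u_0 .$$
Here $f$ is smooth and bistable with $\alpha=f'(a)>0$, and $0\le u_0\in C_c^2(\Omega)$. The set $\Omega_0=\{u_0>a\}$ is nonempty, and $\nabla u_0\neq0$ on $\{u_0=a\}$. Put
$$t^\varepsilon=\frac{\varepsilon|\log\varepsilon|}\alpha,\qquad d^\varepsilon(x)=-\frac\varepsilon\lambda\log\int_{\Omega_0}\varepsilon^{-N}G\Big(\frac{x-y}\varepsilon\Big)dy .$$

**Theorem 4 (singular limit).** *Let $\eta>0$ and $cT<\operatorname{dist}(\Omega_0,\partial\Omega)$; if $\Omega=\mathbb R^N$, let $T=\infty$. There is $C$ such that, for small $\varepsilon$ and $t^\varepsilon+C\varepsilon\le t\le T$,*
$$|u^\varepsilon-1|\le\eta\ \text{ where }d^\varepsilon\le c(t-t^\varepsilon)-C\varepsilon,\qquad u^\varepsilon\le\eta\ \text{ where }d^\varepsilon\ge c(t-t^\varepsilon)+C\varepsilon .$$
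*Moreover $\{u^\varepsilon(\cdot,t)>\eta\}\subset\{u^\varepsilon(\cdot,t)\ge1-\eta\}+B_{C\varepsilon}$.*

While the limit interface is smooth, Laplace's method gives $d^\varepsilon=\operatorname{dist}(\cdot,\Omega_0)+O(\varepsilon)$ near it. So the layer has thickness $O(\varepsilon)$ and lags behind the limit interface by $ct^\varepsilon+O(\varepsilon)$.

We do not treat non-bistable reactions when $m=1$, nor the $p$-Laplacian part of the conjecture in [DGQ].

### Method

If $\Delta\phi=\lambda^2\phi$ and $w=-\lambda^{-1}\log\phi$, then $U(w-ct)$ plus a corrector solves (1) with an error integrable in time, wherever $w$ is nearly planar. Elsewhere the error is of order one. Two observations let us avoid those places.

- Wherever $w$ grows at almost the maximal rate along a long segment, it is nearly planar.
- Perturbing $\phi$ by a small radial solution confines the comparison argument to such points.

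Iterating over dyadic scales then gives a summable total error.

The barriers are of Fife–McLeod type [FM], in the multiplicative form of [AH] when $m>1$. Hopf–Cole transforms were used for nearly planar fronts in [RR1, MN]. Functions like $w_\mu$ appear in [MRR] for forced mean curvature flow and in [GWZ] for KPP equations. The sliding argument in Section 6 follows [BH].

## 2. Barriers

Solutions are bounded, nonnegative weak solutions, and $\langle x\rangle=\sqrt{1+|x|^2}$. In Sections 2–4, constants depend only on $N,m,f$.

Extend $f$ linearly to negative values. Fix $\gamma>0$ and $\delta_0\in(0,\frac18)$ such that $f'\le-4\gamma$ on $[1-2\delta_0,1+2\delta_0]$ and, if $f$ is bistable, on $[-2\delta_0,2\delta_0]$.

We use the following standard facts [V, DF, O].

- Solutions satisfy uniform interior Hölder estimates and are classical where positive. If $u(x,t)>0$, then $u(x,t')>0$ for $t'>t$.
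- (Kato's inequality.) If $u_1$ is a subsolution and $u_2$ a supersolution in an open set, then $v=(u_1-u_2)_+$ satisfies there, in distributions,
$$v_t\le\Delta(\mathsf av)+\mathsf bv.\tag{3}$$
Here $\mathsf a\ge0$ and $\mathsf b$ are the difference quotients of $s^m$ and $f(s)$ between $u_1$ and $u_2$.

Testing (3) with $e^{-\kappa\langle x-y\rangle}$, $\kappa$ small, gives comparison and local continuous dependence on the data. It also shows that $\|v\|:=\sup_y\int ve^{-\kappa\langle x-y\rangle}dx$ grows at most exponentially, and that
$$\|v(t+1)\|\le e^{-\gamma}\|v(t)\|\quad\text{if }\mathsf b\le-4\gamma\text{ on }\{v>0\}\text{ during }[t,t+1].\tag{4}$$

On $(-\infty,\omega)$ put $Q=(U^m)''/U'=-c-f(U)/U'$. The functions $A$ and $Q$ are bounded and Lipschitz, and $Q(-\infty)>0$. At an infinite endpoint this follows from the exponential approach of the profile to a saddle point. At $z=0$, for $m>1$, we have $A'(0^-)=-(m-1)c$, $Q(0^-)=-c$, and
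$$Q'=-f'(U)+(m-1)\frac{f(U)}U\Big(\frac Q{A'}-1\Big).$$

Write $\mathcal Lu=u_t-\Delta u^m-f(u)$. For a function $Z(x,t)$ we have, on $\{Z<\omega\}$,
$$\mathcal L[U(Z)]=U'(Z)\,\mathcal N[Z],\qquad\mathcal N[Z]=Z_t+c-A(Z)\Delta Z-Q(Z)(|\nabla Z|^2-1).$$
Define $U_q^\pm=(1\pm q)U$ if $m>1$, and $U^\pm_q=U\pm q$ if $m=1$.

**Lemma 2.1.** *There is $C_0$ such that, if $0<q(t)\le\delta_0$, $|q'|\le\gamma q$ and $|Z_t|+|\nabla Z|+|A(Z)\Delta Z|\le 2c+2+mN$, then on $\{Z<\omega\}$*
$$\pm\mathcal L[U_q^\pm(Z)]\ge|U'(Z)|\big(\mp\mathcal N[Z]-C_0q\big)+\gamma q\,\mathbf 1_{\{|Z|\ge C_0\}}.$$

*Proof.* Let $m>1$. The factor $1\pm q$ changes $U'Z_t$ and $\Delta U^m(Z)$ by $O(q|U'|)$. The remaining contribution is $q'U\mp\big(f((1\pm q)U)-f(U)\big)$. It is at least $\gamma q$ where $U\ge1-\delta_0$. Elsewhere it is at least $-CqU\ge-Cq|U'|$.

If $m=1$, the extra term is $q'\mp(f(U\pm q)-f(U))$. It is at least $\gamma q$ where $U\notin[\delta_0,1-\delta_0]$, and at least $-Cq|U'|$ elsewhere. ∎

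When $m>1$, our functions $Z$ vanish transversally on smooth hypersurfaces. Since $U$ and $(U^m)'$ vanish at $0$, a differential inequality on $\{Z<0\}$ then holds weakly across $\{Z=0\}$.

Fix $\delta\in(0,\delta_0/4)$, sufficiently small in terms of $N,m,f$. Put $\delta_*=\delta$ if $m=1$, and $\delta_*=0$ if $m>1$.

**Lemma 2.2.** *Let $u$ be a solution.*

(i) *If $u\ge1-\delta$ on $B(x,r)\times[t-r,t]$, then $u(x,t)\ge1-Ce^{-r/C}$. If $m=1$ and $u\le\delta$ there, then $u(x,t)\le Ce^{-r/C}$.*

(ii) *Let $m>1$ and $T>0$. There is $\kappa_T>0$ such that, if $u(\cdot,t)=0$ on $B(x,r)$ and $u^{m-1}\le\kappa_Tr^2$ on $B(x,r)\times[t,t+T]$, then $u(x,\cdot)=0$ on $[t,t+T]$. For bistable $f$ and $r=1$ one may take $T=\infty$.*

(iii) *There is $r_0$ such that, if $u(\cdot,t)\ge1-\delta$ on $B(y,r_0)$, then $u(x,t')\ge1-\delta$ whenever $c(t'-t)\ge|x-y|+C\log(2+|x-y|)$.*

(iv) *For $r\ge C$ there is $t_r$ with $r-C\log r\le ct_r\le r$ and the following property. If $u(\cdot,t)\le1+\delta/2$ everywhere and $u(\cdot,t)\le\delta_*$ on $B(x,r)$, then $u(x,t+t_r)\le\delta_*$.*

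*Proof.* (i) Where it is positive, $v=1-u^m$ (respectively $v=u$) satisfies $v_t\le mu^{m-1}\Delta v-v/C$. Compare with $e^{-(t'-t+r)/C'}+e^{(\langle x'-x\rangle-r)/C'}$ for large $C'$.

In the other parts, move the centre of the ball and the initial time to the origin.

(ii) The function $\bar u=(\kappa e^{kt}|x|^2)^{1/(m-1)}$ satisfies $\Delta\bar u^m=C\kappa e^{kt}\bar u$. It is a supersolution on $[0,T]$ for $k$ large and then $\kappa$ small. For the last assertion take $k=0$.

(iii) Take $Z=\langle x\rangle-\varrho(t)$, with $q=(\delta^{-1}+ct/2)^{-1}$, $\varrho(0)=\delta^{-1}$ and $\varrho'=c-C_1q$. Here $C_1$ is large and independent of $\delta$, and $C_1\delta\le c/2$. Then $\varrho\ge1/q$ and $\mathcal N[Z]=C_1q+O(1/\langle x\rangle)$.

Where $\langle x\rangle\ge\varrho/2$, the error term is $O(q)$. Elsewhere $|Z|\ge\varrho/2$, so $C|U'(Z)|\le\gamma/\varrho\le\gamma q$. By Lemma 2.1, $U^-_q(Z)$ is a subsolution. Initially it is at most $1-\delta$, and it is nonpositive outside a fixed ball. Since $\varrho\ge ct-C\log(2+t)$, the claim follows.

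(iv) Take $Z=\varrho(t)-\langle x\rangle$, with $q=\delta e^{-\gamma t}+1/\varrho$, $\varrho(0)=r-C$ and $\varrho'=-c-C_1q$. By the same computation, $U_q^+(Z)$ is a supersolution until the time $t_r$ at which $\varrho=4/\delta$. It lies above $u$ initially and is at most $\delta_*$ at $(0,t_r)$. Finally, $\int_0^{t_r}q\le C\log r$. ∎

The next lemma determines the value of $\lambda$.

**Lemma 2.3 (corrector).** *There is $\chi\in C^2(-\infty,\omega)$ with*
$$A\chi''+(2Q+c)\chi'=\lambda A+Q,\tag{5}$$
*and $|\chi|\le C|z|$, $\ |\chi'|+|A\chi''|\le C$, $\ |\chi\chi''|\le C(1+|z|)$.*

*Proof.* If $m=1$, take $\chi=z/2$. Let $m>1$. We have $\rho'/\rho=(2Q+c)/A$. This has a positive limit at $-\infty$, so $\int_{-\infty}^z\rho\le C\rho(z)$ for $z\le-1$. Near $0$ we have $\rho/A\le-2\rho'/c$, so $\int_z^0\rho/A\le2\rho(z)/c$. Hence $\lambda$ is well defined, and
$$y(z)=\frac1{\rho(z)}\int_{-\infty}^z\Big(\lambda-\frac c{2A}\Big)\rho=-\frac1{\rho(z)}\int_z^0\Big(\lambda-\frac c{2A}\Big)\rho$$
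is bounded. The function $\chi=\int_0^z(\frac12+y)$ solves (5). The bounds follow from (5) and $A\ge\min(1,|z|)/C$. ∎

For $m>1$ we set $\chi=0$ on $[0,\infty)$.

## 3. Potentials

Write $G=e^{-\lambda g}$, and let $I(x)$ be the mean of $e^{\lambda x\cdot e}$ over $e\in S^{N-1}$. The asymptotics of Bessel functions give
$$g=|x|+\tfrac{N-1}{2\lambda}\log|x|+\text{const}+o(1),\qquad\lambda^{-1}\log I=|x|+O(\log(2+|x|)).$$
Both $k=g$ and $k=\lambda^{-1}\log I$ satisfy, for $|x|\ge1$,
$$\big|\nabla k-x/|x|\big|\le C/|x|,\qquad|D^jk|\le C|x|^{1-j}\quad(2\le j\le4).\tag{6}$$

A *potential* is a bounded function $\phi=G*\nu$ with $\nu\ge0$ a nonzero measure. Every bounded, positive, continuous supersolution of $\lambda^2-\Delta$ is a potential. We write $w=-\lambda^{-1}\log\phi$ and $d=\operatorname{dist}(\cdot,\operatorname{supp}\nu)$. Where $d\ge1$,
$$\Delta w+\lambda(1-|\nabla w|^2)=0,\qquad|\nabla w|\le1+C/d.\tag{7}$$
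For $2\le r<d(x)$, the mean of $\phi$ over $\partial B(x,r)$ is $I(re_1)\phi(x)$. Hence
$$\text{there is }y\text{ with }|y-x|=r\text{ and }w(y)\le w(x)-r+C\log r.\tag{8}$$
Both (7) and (8) also hold for $w_\mu$, with $d=\infty$.

**Lemma 3.1.** *Let $p=x+rn$ with $|n|=1$, $r\ge1$ and $d(x)\ge2r$. Suppose that $w(p)-w(x)\ge r-H$, where $H\ge1$. Then*
$$|\nabla w(x)-n|\le C(H/r)^{1/2},\qquad|D^jw(x)|\le C(H/r)^{j/2}\quad(2\le j\le4),\tag{9}$$
$$w(x+\ell n)-w(x)\ge\ell-CH\ell/r\qquad(0<\ell\le r/2).\tag{10}$$

*Proof.* Let $\mathbb E$ denote integration against the probability measure $G(x-y)\,d\nu(y)/\phi(x)$. Write $x-y=\varrho e$ with $|e|=1$ and $\varrho\ge2r$. From $|p-y|^2=(\varrho+r)^2-\varrho r|e-n|^2$ and (6) we get
$$g(p-y)-g(x-y)\le r-\tfrac r3|e-n|^2+C.$$
Since $\mathbb Ee^{-\lambda(g(p-y)-g(x-y))}=\phi(p)/\phi(x)\le e^{-\lambda(r-H)}$, it follows that
$$\mathbb E\,e^{\lambda r|e-n|^2/3}\le Ce^{\lambda H}.\tag{11}$$
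Thus $\mathbb E|e-n|^j\le C(H/r)^{j/2}$ for $j\le4$.

Differentiate $\Phi(z)=e^{\lambda n\cdot z}\phi(z)$ under the integral sign. Using (6) and $r^{1-i}\le r^{-i/2}$ for $i\ge2$, we get $|D^j\Phi(x)|\le C(H/r)^{j/2}\Phi(x)$ for $1\le j\le4$. Taking logarithms gives (9).

Finally, $g(x+\ell n-y)-g(x-y)\ge\ell-\frac\ell2|e-n|^2-C\ell/r$. Jensen's inequality with the exponent $3\ell/(2r)\le1$, together with (11), gives (10). ∎

We call $x$ **$R$-flat** if there is $p$ with $|p-x|=R^{4/5}$ and $w(p)-w(x)\ge R^{4/5}-1$.

## 4. The main estimate

In this section $e^{-\lambda w}$ is a potential, and $u$ is a solution for $0\le t\le\tau$, where $\tau\le\infty$. We assume
$$u\le1+\tfrac\delta2e^{-\gamma t}.\tag{12}$$
The *rough bounds* are
$$(\mathrm R_K^-):\ \ u\ge1-\delta\text{ where }ct>w+K,\qquad\quad(\mathrm R_K^+):\ \ u\le\delta_*\text{ where }ct<w-K.$$
They are required only for $ct\ge K$. The *fine bounds* at a point $x$ are
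$$F^-(x;s,q):\ u(x,t)\ge U_q^-(w(x)-ct+s),\qquad F^+(x;s,q):\ u(x,t)\le U^+_q(w(x)-ct-s).$$
They are required for all $t\le\tau$ with $ct\ge w(x)/2$, and they become weaker as $s$ or $q$ increases. The next two results hold for each sign separately.

**Lemma 4.1 (one step).** *There are $R_*$ and $C_2$ with the following property. Let $R\ge R_*$, $K\le\frac12\log^2R$, $0\le s\le\log R$ and $0<q_0\le2\delta$. Assume $(\mathrm R_K^\pm)$, and let $x_0$ be $R$-flat with $d(x_0)\ge10R$ and $w(x_0)\ge10R$. Suppose that $F^\pm(x;s,q_0)$ holds at every $x$ such that*
$$|w(x_0)-w(x)-R|\le R^{4/5},\quad|x-x_0|\le R+3R^{4/5},\quad x\text{ is }R'\text{-flat for all }R'\in[1,2R].\tag{13}$$
*Then $F^\pm(x_0;\,s+C_2q_0+R^{-1/6},\,R^{-1/6})$ holds.*

*Proof.* Put $\ell=R^{4/5}$, $\Lambda=\log^2R$ and $\epsilon=R^{-1/6}$. The symbol $\tilde O$ hides powers of $\log R$. On $B(x_0,5R)$ we have $|\nabla w|\le2$.

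*Step 1: the tails.* Let $x\in B(x_0,4R)$, $ct\ge5R$ and $q\ge R^{-2}$. We claim that
$$\begin{aligned}\text{(sign }-)\quad&u(x,t)\ge U_q^-(z)&&\text{if }w(x)-ct\le-\Lambda\ \text{ or }\ z\ge\Lambda/2,\\ \text{(sign }+)\quad&u(x,t)\le U_q^+(z)&&\text{if }w(x)-ct\ge\Lambda\ \text{ or }\ z\le-\Lambda/2.\end{aligned}\tag{14}$$
Under the condition on $w-ct$, the rough bound holds on a backward cylinder of size $\Lambda/C$. Lemma 2.2(i) then applies, and $Ce^{-\Lambda/C}\le R^{-2}$. Under the condition on $z$, we have $U_q^-(z)\le0$, respectively $U_q^+(z)\ge1+R^{-2}/2\ge u$ by (12).

*Step 2: the perturbed phase.* Let $p$ be as in the definition of $R$-flatness of $x_0$. Put
$$\psi(x)=\frac{\phi(x_0)}R\,\frac{I(x-p)}{I(x_0-p)},\qquad h=\frac\psi\phi,\qquad W=\begin{cases}w+h&\text{for the sign }-,\\ w-\lambda^{-1}\log(1+h)&\text{for the sign }+.\end{cases}$$
Since $\Delta\psi=\lambda^2\psi$, we have $\Delta h=2\lambda\nabla w\cdot\nabla h$. With $\sigma=1-|\nabla W|^2$ this gives
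$$\Delta W+\lambda\sigma=\begin{cases}-\lambda|\nabla h|^2&\text{for the sign }-,\\0&\text{for the sign }+.\end{cases}\tag{15}$$
Let $ct_1=w(x_0)-R$ and $ct_2=\min(w(x_0)+\Lambda,c\tau)$. If $t_2<t_1$, the conclusion follows from (14). Otherwise define, for $j=1,2$,
$$\mathcal Z_j=\{(x,t)\in B(x_0,4R)\times[t_1,t_2]:\ |w-ct|<j\Lambda,\ |W-ct|<j\Lambda\}.$$

*Step 3: $W$ is nearly planar on $\mathcal Z_2$.* There $|W-w|\le4\Lambda$, so $\log h\le C\Lambda$. On the other hand,
$$\lambda^{-1}\log h=w(x)-w(x_0)+|x-p|-\ell+O(\log R).$$
Therefore
$$|x-p|\le w(x_0)+\ell-w(x)+C\Lambda\le w(p)-w(x)+C\Lambda.\tag{16}$$
In particular $|x-p|\le R+2\ell$ and $|x-x_0|\le R+3\ell$. So the closure of $\mathcal Z_1$ is a compact subset of $\mathcal Z_2$. Also $2|x-p|\ge w(p)-w(x)\ge\ell-1-3\Lambda$, so $|x-p|\ge\ell/3$.

By (16), Lemma 3.1 applies with $H=C\Lambda$. Together with (6) for $I$, it gives
$$D^jw=\tilde O(\ell^{-j/2})\quad(2\le j\le4),\qquad D^j\log h=\tilde O(\ell^{-j/2})\quad(1\le j\le4).$$
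For the sign $-$ we have $h\le4\Lambda$. For the sign $+$ we use that $y\mapsto\log(1+e^y)$ has bounded derivatives. In both cases $D^j(W-w)=\tilde O(\ell^{-j/2})$ for $1\le j\le4$. Solving (15) for $\sigma$, we obtain
$$|\sigma|+|\Delta W|=\tilde O(\ell^{-1}),\qquad|\nabla\sigma|+|\Delta\sigma|=\tilde O(\ell^{-3/2})\qquad\text{on }\mathcal Z_2.\tag{17}$$

If $(x,t_1)\in\mathcal Z_2$, then $2|x-p|\ge w(p)-w(x)\ge R$. By (10), $x$ is $R'$-flat for all $R'\le2R$. So $x$ satisfies (13).

*Step 4: the barrier.* Set
$$q(t)=q_0e^{-\gamma(t-t_1)}+R^{-2},\qquad\zeta(t)=s+\frac\epsilon4+\int_{t_1}^t\Big(2C_0q+\frac{c\epsilon}{8R}\Big),$$
$$\xi=W-ct\mp\zeta,\qquad Z=\xi+\sigma\chi(\xi).$$
With $C_2=2C_0/\gamma$, we have $\zeta\le s+C_2q_0+\epsilon/2+C/R$. On $\mathcal Z_2$ we have $|\xi|\le3\Lambda$ and $|Z-\xi|=\tilde O(\ell^{-1})\le\epsilon/4$, and $Z$ has the sign of $\xi$.

By (17), Lemma 2.3 and the Lipschitz continuity of $A$ and $Q$,
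$$\begin{aligned}Z_t+c&=\mp\zeta'(1+\sigma\chi')-c\sigma\chi',\\ Q(Z)(|\nabla Z|^2-1)&=Q\sigma(2\chi'-1)+\tilde O(\ell^{-3/2}),\\ A(Z)\Delta Z&=A(\Delta W+\sigma\chi'')+\tilde O(\ell^{-3/2}).\end{aligned}$$
On the right, $A,Q,\chi$ are evaluated at $\xi$. Equation (5) now gives the cancellation
$$\mathcal N[Z]=\mp\zeta'(1+\sigma\chi')-A\,(\Delta W+\lambda\sigma)+\tilde O(R^{-6/5}).$$
By (15),
$$\mp\mathcal N[Z]\ge\tfrac12\zeta'-\tilde O(R^{-6/5})=C_0q+\tfrac c{16}R^{-7/6}-\tilde O(R^{-6/5})\ge C_0q.$$
By Lemma 2.1, $U_q^+(Z)$ is a supersolution on $\mathcal Z_2$, respectively $U_q^-(Z)$ is a subsolution.

*Step 5: comparison.* On $\mathcal Z_2$ let $v=\big(\pm(u-U_q^\pm(Z))\big)_+$. It vanishes at $t=t_1$. Indeed, the points concerned satisfy (13), and there $\mp(Z-w+ct_1)\ge s$.

It also vanishes on $\mathcal Z_2\setminus\mathcal Z_1$. For the sign $-$ we have $W\ge w$, so at such points $w-ct\le-\Lambda$ or $W-ct\ge\Lambda$. In the second case $Z\ge\Lambda/2$, so (14) applies in both. The sign $+$ is symmetric.

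Hence $v$, extended by zero, has compact support in $x$ and satisfies (3) everywhere. Gronwall's lemma gives $v=0$.

At $x_0$ we have $h=1/R$. So for $|w(x_0)-ct|\le\Lambda$ we have $(x_0,t)\in\mathcal Z_2$, $q(t)\le\epsilon$, and $|Z-w(x_0)+ct|\le s+C_2q_0+\epsilon$. This proves the conclusion for these times. The other times are covered by (14). ∎

**Proposition 4.2.** *There are $R_*$ and $C_3$ with the following property. Let $R\ge R_*$, $K\le\frac12\log^2R$, $0<q\le\delta$ and $L\ge0$. Assume $(\mathrm R^\pm_K)$ and $d\ge(w-L)/2$. Let $x_0$ be $R$-flat with $w(x_0)\ge L+20R$. Call $x$ terminal if*
$$18R\le w(x)-L\le20R,\qquad|x-x_0|\le w(x_0)-w(x)+C_3(w(x_0)-L)^{4/5}.$$
*If $F^\pm(x;q,q)$ holds at every terminal point, then $F^\pm\big(x_0;C_3(q+R^{-1/6}),R^{-1/6}\big)$ holds.*

*Proof.* Suppose the conclusion fails, and put $s_0=C_3(q+R^{-1/6})$. We construct points $x_j$. As long as $\ell_j:=w(x_j)-L\ge20R$, set
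$$R_j=\min(2^jR,\ell_j/20),\qquad q_j=2R_j^{-1/6}+q\mathbf 1_{\{\ell_j\le23R\}},\qquad s_{j+1}=s_j-C_2q_j-R_j^{-1/6}.$$

Assume that $x_j$ is $R_j$-flat and that $F^\pm(x_j;s_j,R_j^{-1/6})$ fails. Provided $s_{j+1}\ge0$, Lemma 4.1 gives a point $x_{j+1}$ at which $F^\pm(x_{j+1};s_{j+1},q_j)$ fails. This point satisfies (13) relative to $(x_j,R_j)$, so
$$\ell_j-2R_j\le\ell_{j+1}\le\ell_j-R_j/2 .$$
If $\ell_{j+1}\ge20R$, then $0.9R_j\le R_{j+1}\le2R_j$. So $x_{j+1}$ is $R_{j+1}$-flat and $q_j\ge R_{j+1}^{-1/6}$, and the construction continues.

The values $R_j=2^jR$ increase geometrically. Each index with $R_j=\ell_j/20$ gives $\ell_{j+1}\le\frac{39}{40}\ell_j$. All $R_j$ lie in $[R,\ell_0]$. So along any part of the construction,
$$\sum R_j^{-1/6}\le CR^{-1/6},\qquad\sum R_j^{4/5}\le C\ell_0^{4/5},$$
and at most seven indices have $20R\le\ell_j\le23R$. For $C_3$ large, and then $R_*$ large, it follows that $q\le s_j\le\log R$ throughout.

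The construction ends at an index $k$ with $18R\le\ell_k<20R$. Summing (13) shows that $x_k$ is terminal. Since $s_k\ge q$ and $q_{k-1}\ge q$, the bound $F^\pm(x_k;q,q)$ fails. This is a contradiction. ∎

## 5. Proof of Theorem 1

All constants in this section are independent of $E$. With $d=\operatorname{dist}(\cdot,E+B_1)$, the function $w_E$ is uniformly Lipschitz, and
$$d/2-C_4\le w_E\le2d+C_4 .$$
By comparison with the ODE, (12) holds after a fixed shift of the origin of time. We use two further facts.

- (a) For each $\ell$ there is $T$ such that $u\ge1-\delta$ on $\{w_E\le\ell\}\times[T,\infty)$. This holds because $\underline u_0$ spreads.
- (b) For each $T$ there is $\ell$ such that $u\le\delta_*$ on $\{w_E\ge\ell\}\times[0,T]$. This follows from Lemma 2.2(ii), or from continuous dependence if $m=1$.

Fix a large $R$, put $K=\frac12\log^2R$, and fix $\tau<\infty$. In the next two arguments, $C$ is independent of $R$ and $\tau$.

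**Lower bound.** Let
$$D=\sup\{ct-w_E(x):\ u(x,t)<1-\delta,\ 0\le t\le\tau\}<\infty .$$
We show that $D$ is bounded independently of $\tau$ and $E$. Suppose it is very large, depending on $R$. Put $w=w_E+D-K$ and $L=D-K+C_4$. Then $(\mathrm R_K^-)$ holds and $d\ge(w-L)/2$.

There is a point with $u(x_0,t_0)<1-\delta$ and
$$ct_0\ge w(x_0)+K-1.\tag{18}$$
Here $t_0$ is large, so $w_E(x_0)$ and $d(x_0)$ are large by (a).

By (8) there is $x_1\in\partial B(x_0,R)$ with $w(x_1)\le w(x_0)-R+C\log R$. By (10), with $p=x_0$, every point of $B(x_1,r_0)$ is $R$-flat.

At a terminal point $x$ we have $w_E(x)\le20R+C_4$, and $F^-(x;\delta,\delta)$ concerns only times with $ct\ge L/2$. So it holds by (a). Proposition 4.2 gives $u\ge1-\delta$ on $B(x_1,r_0)$ at a time $t_1\le t_0$ with $ct_1=w(x_1)+C$.

By Lemma 2.2(iii), $u(x_0,t)\ge1-\delta$ whenever $ct\ge w(x_0)+C\log R$. For large $R$ this contradicts (18).

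**Upper bound.** Let
$$D=\sup\{w_E(x)-ct:\ u(x,t)>\delta_*,\ 0\le t\le\tau\},$$
which is finite by (b). Suppose it is very large. Put $w=w_E-D+K$ and $L=0$. Then $(\mathrm R_K^+)$ holds and $d\ge w/2$. There is a point with $u(x_0,t_0)>\delta_*$ and $w(x_0)-ct_0\ge K-1$. By (b), $t_0$ is large.

By Lemma 2.2(iv), there is $x_1\in B(x_0,R)$ with $u(x_1,t_1)>\delta_*$, where $t_1=t_0-t_R$. Hence
$$w(x_1)\le ct_1+K\le w(x_0)-R+C\log R.$$
By (7), $w(x_1)\ge w(x_0)-|x_1-x_0|-C$. It follows that $|x_1-x_0|\ge R/2$, that $x_1$ is $R$-flat by (10), and that
$$w(x_1)-ct_1\ge K-C\log R.\tag{19}$$

At a terminal point $x$, the inequality in $F^+(x;\delta,\delta)$ holds for $ct\ge20R+C$ by (12). It holds at earlier times by (b), since $w_E(x)\ge D-K$. Proposition 4.2 and (19) give $u(x_1,t_1)\le\delta_*$, a contradiction.

Letting $\tau\to\infty$, we obtain both rough bounds for $w_E$, with a uniform constant. Lemma 2.2(i) and (12) turn them into (2).

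**Data with a positive background.** Let $f$ be bistable. The lower bound follows by comparison, so we need only the upper one.

The function $v_0=(U_\delta^-(\langle x\rangle-\delta^{-1}))_+$ spreads, by the proof of Lemma 2.2(iii). The same computation shows that it is a stationary subsolution. Let $v$ be the solution with datum $\sup_{y\in E}v_0(\cdot-y)$. It is nondecreasing in $t$, and the part of the theorem already proved applies to it.

For large $t$ we have $v_t\ge1/C$ on $\{\delta/2\le v\le1-\delta/2\}$. Otherwise a limit of translates, with $E$ allowed to vary, would satisfy $\tilde v_t\ge0$ and $\tilde v_t(0,0)=0$, with $\tilde v(0,0)$ in this range. By the strong maximum principle, $\tilde v(0,t)$ would be constant for $t\le0$. This contradicts (2).

Write $v^s=v(\cdot,\cdot+s)$. Suppose that $\|(u-v^s)_+(t)\|\le q$, with $s\ge0$, $t$ large and $q$ small. By (3) and Hölder continuity, $u\le v^s+Cq^\beta$ on $[t,t+1]$ for some $\beta>0$. Put $s'=s+C'q^\beta$ with $C'$ large. Then $u\le v^{s'}$ wherever $\delta/2\le v^s\le1-\delta$. So wherever $u>v^{s'}$, both functions lie in $[0,\delta]$ or both lie in $[1-\delta,1+\delta]$. By (4),
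$$\|(u-v^{s'})_+(t+1)\|\le e^{-\gamma}q .$$

The starting assumption holds for some fixed $t$ and $s$. Indeed, given $\epsilon>0$, comparison with the ODE and continuous dependence give a large time at which $u\le1+\epsilon$ everywhere and $u\le\epsilon$ outside some $E+B_{M'}$. On that set, $v^s\ge1-\epsilon$ for large $s$.

On iterating, the shifts are summable, and we obtain
$$u(x,t)\le v(x,t+C)+Ce^{-t/C}.\tag{20}$$
This completes the proof. ∎

## 6. Proof of Theorem 2

The function $w_\mu$ is concave. Its gradient at $x$ is the barycentre of the probability measure proportional to $e^{-\lambda x\cdot e}d\mu(e)$. So if $|\nabla w_{\mu_n}(x_n)|\to1$, then along a subsequence
$$w_{\mu_n}(x_n+x)-w_{\mu_n}(x_n)\to e\cdot x\quad\text{locally uniformly, for some }e\in S^{N-1}.$$
We call such sequences *planar*. Two consequences will be used.

- If $e\in\operatorname{supp}\mu$, the points $x-re$ form a planar sequence as $r\to\infty$, and $w_\mu(x-re)\to-\infty$.
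- If $|\nabla w_\mu(x)|$ is close enough to $1$, depending only on $R$, then $x$ is $R$-flat, even with $1/2$ in place of $1$ in the definition.

An entire solution $0\le u\le1$ *follows* $\mu$ if, for some $K$, both bounds $(\mathrm R_K^\pm)$ hold with $w_\mu$ for all $t\in\mathbb R$. By Lemma 2.2(i), this is property 1 of Theorem 2. It is *tuned* to $\mu$ if it also has property 2.

### 6.1 Fronts follow measures

**Lemma 6.1.** *An entire solution is a front if and only if it follows some $\mu\in\mathcal M$.*

*Proof.* A solution that follows $\mu$ has bounded width by (8).

Conversely, let $u$ be a front, and fix a spreading datum $\theta\mathbf 1_{B_r}$ with $\theta<1$. By compactness and the strong maximum principle, for small $\eta$ the inequality $u(y,t)>1-\eta$ implies $u(\cdot,t)\ge\theta$ on $B(y,r)$. The set $E_n=\{u(\cdot,-n)>1-\eta\}$ is nonempty for large $n$, since otherwise bounded width forces $u\equiv0$.

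Apply Theorem 1 from time $-n$, together with (20) if $f$ is bistable. With $w_n=w_{E_n}-cn$, we obtain for $t\ge C-n$
$$u\ge1-\delta\ \text{ where }ct\ge w_n+C,\qquad u\le\delta_*+Ce^{-(t+n)/C}\ \text{ where }ct\le w_n-C.$$
The function $u$ takes a value above $2\delta$. It also takes a value below $1-\delta$, since otherwise $u\equiv1$. Hence the uniformly Lipschitz functions $w_n$ are locally bounded, and $\operatorname{dist}(0,E_n)\to\infty$.

A subsequence of $e^{-\lambda w_n}$ therefore converges to a positive solution of $\Delta\phi=\lambda^2\phi$ on $\mathbb R^N$. Every such solution equals $e^{-\lambda w_\mu}$ for a unique $\mu\in\mathcal M$ [CL]. Thus $u$ follows $\mu$. ∎

### 6.2 Sliding

**Lemma 6.2.** *Let $u_1$ and $u_2$ follow $\mu$, and let*
$$s^*=\inf\{s:\ u_1\le u_2(\cdot,\cdot+s')\text{ for all }s'\ge s\}.$$
*Then $s^*$ is finite. There is a planar sequence $x_n$ such that the limits $\hat u_i$ of $u_i(x_n+\cdot,\,w_\mu(x_n)/c+\cdot)$ satisfy $\hat u_1=\hat u_2(\cdot,\cdot+s^*)$ wherever $\hat u_1>0$.*

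*Proof.* Write $w=w_\mu$ and $u_2^s=u_2(\cdot,\cdot+s)$.

*Step 1.* We claim that there is $\delta_1\in(0,\delta]$, with $\delta_1\ge\delta_*$, such that the following holds. If $u_2^s\ge1-\delta$ or $u_1\le\delta_1$ at each point where $u_1>u_2^s$, then $u_1\le u_2^s$.

In this situation $(u_1-u_2^s)_+$ splits into two parts with disjoint supports, and each satisfies (3). The part where $u_2^s\ge1-\delta$ is bounded for all $t\in\mathbb R$, so it vanishes by (4). If $m=1$, the same holds for the other part $v$, with $\delta_1=\delta$.

If $m>1$, then $|w-ct|\le K$ and $\mathsf a\le m\delta_1^{m-1}$ on $\{v>0\}$. There the weight $\Theta=e^{k(w-ct)-\langle x\rangle}$ satisfies
$$\Theta_t+\mathsf a\Delta\Theta+\mathsf b\Theta\le(-ck+C\delta_1^{m-1}k^2+C)\Theta\le-\Theta,$$
for $k$ large and then $\delta_1$ small. Thus $e^t\int v\Theta\,dx$ is nonincreasing and tends to $0$ as $t\to-\infty$. So $v=0$.

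*Step 2.* By Step 1 and the rough bounds, $u_1\le u_2^s$ for all large $s$. The inequality fails for very negative $s$, so $s^*$ is finite.

Choose $s_n\to s^*$ for which it fails. By Step 1, there are points $(y_n,t_n)$ where $u_1>u_2^{s_n}$, $u_1>\delta_1$ and $u_2^{s_n}<1-\delta$. Then $w(y_n)-ct_n$ is bounded.

Translate these points to the origin and pass to the limit. We obtain $\tilde w=w_{\tilde\mu}$ and solutions $\tilde u_1\le\tilde u_2^{s^*}$ that follow $\tilde\mu$. They take the same positive value at the origin.

Let $O$ be the component of $\{\tilde u_1(\cdot,0)>0\}$ containing $0$. The strong maximum principle and persistence of positivity give
$$\tilde u_1=\tilde u_2^{s^*}\quad\text{on }\{x\in O,\ t\le0,\ \tilde u_1>0\}.\tag{21}$$

*Step 3.* The set $O$ contains a point $y$ with $\tilde w(y)<-K$. If $m=1$, this is clear because $O=\mathbb R^N$. If $m>1$, then $\tilde u_1=0$ on $\partial O\times(-\infty,0]$, so $\tilde u_1\mathbf 1_O$ is a subsolution for $t\le0$. If $\tilde w\ge-K$ on $O$, this subsolution would vanish for $ct<-2K$, hence up to $t=0$. That is impossible.

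Since $\nabla\tilde w(y)$ is a barycentre, there is $e\in\operatorname{supp}\tilde\mu$ with $e\cdot\nabla\tilde w(y)\ge0$. By concavity, the ray $y_r=y-re$ lies in $\{\tilde w<-K\}$, and hence in $O$. So do the balls $B(y_r,|\tilde w(y_r)|-K)$, whose radii tend to infinity.

Translate (21) by $(y_r,\tilde w(y_r)/c)$ and let $r\to\infty$. A diagonal argument gives the required sequence. ∎

**Corollary 6.3.** (i) *At most one solution is tuned to $\mu$.* (ii) *Fronts are nondecreasing in $t$.* (iii) *A solution following a Dirac mass at $e$ equals $U(x\cdot e-ct+b)$ for some $b$.*

*Proof.* (i) For two tuned solutions, $\hat u_i(0,t)=U(-ct)$. Hence $s^*=0$ and $u_1\le u_2$. Now exchange the two.

(ii) Take $u_1=u_2$. If $s^*>0$, iterating the identity in Lemma 6.2 from a point where $\hat u_1=1/2$ contradicts $(\mathrm R^-_K)$.

(iii) The same argument, with $u_2=u(\cdot+y,\cdot+e\cdot y/c)$, gives $u\le u_2$ for every $y$. So $u$ is a function of $x\cdot e-ct$. It is monotone by (ii), and is therefore a translate of $U$. ∎

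### 6.3 Existence

The next lemma checks the hypothesis of Proposition 4.2.

**Lemma 6.4.** *Let $R$ and $K$ be as in Proposition 4.2. Let $u_n$ satisfy both bounds $(\mathrm R^\pm_K)$ with functions $w_n$ such that $|w_n(x)-w_n(0)|\le K(1+|x|)$ and $w_n(0)\to b\ge18R$. Suppose that $\limsup_n\sup u_n\le1$, and that $u_n\to U(e\cdot x+b-ct)$ locally uniformly for $t>0$. Then, for each $q\in(0,\delta]$, both bounds $F^\pm(0;q,q)$ hold for large $n$.*

*Proof.* For $ct\ge b+C_q$, use Lemma 2.2(i) and $U_q^+(-\infty)=1+q$. The remaining times form a compact interval. On it the limiting inequalities are strict if $m=1$.

Let $m>1$. The lower inequality is trivial for $ct\le b+q/2$, and strict in the limit for $ct\ge b+q/2$. The upper one is strict in the limit for $ct\ge b-q/2$. Finally, $u_n\to0$ uniformly on $B_{q/2}\times\{b/3\le ct\le b-q/2\}$, and $u_n=0$ on the bottom of this cylinder by $(\mathrm R_K^+)$. Lemma 2.2(ii) gives $u_n(0,t)=0$ for these times. ∎

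Fix $\mu\in\mathcal M$ and put $w_n=(w_\mu+n)_+$. Then $e^{-\lambda w_n}$ is a potential with $d\ge w_n$. Let $u_n$ be the solution with datum $U(w_\mu+n)$.

By (8), Theorem 1 applies to $u_n$ with $E=\{w_\mu+n<-C\}$, using a background if $m=1$. The potentials $e^{-\lambda w_E}$ and $e^{-\lambda w_n}$ are comparable on $\{w_n=0\}$, which contains the supports of both measures. By the maximum principle they are comparable everywhere. So $(u_n,w_n)$ satisfies both rough bounds, with $K$ independent of $n$ and $\mu$.

Let $R$ be large, and let $x_0$ be $R$-flat for $w_\mu$. We apply Proposition 4.2 with $L=0$ and $q=R^{-1/6}$. If $x_n$ is terminal for $w_n$, concavity gives
$$|\nabla w_\mu(x_n)|\ge\frac{w_\mu(x_0)-w_\mu(x_n)}{|x_0-x_n|}\ge\frac{n-O(1)}{n+O(n^{4/5})}\to1.\tag{22}$$
So $x_n$ is a planar sequence. By continuous dependence, $u_n(x_n+\cdot,\cdot)\to U(e\cdot x+b-ct)$ along a subsequence, with $b=\lim w_n(x_n)$. By Lemma 6.4, for large $n$ the bounds $F^\pm(x;q,q)$ hold at all terminal points. Hence $F^\pm(x_0;2C_3R^{-1/6},R^{-1/6})$ holds.

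Any limit of $u_n(\cdot,\cdot+n/c)$ is therefore tuned to $\mu$, with estimates independent of $\mu$. It is unique by Corollary 6.3(i), and we call it $u_\mu$.

### 6.4 Every front is some $u_\mu$

We treat two cases together. The second is needed for Theorem 3.

- **Case I.** The solution $u$ follows $\mu_0$. Put $w=w_{\mu_0}$ and $L_n=-n$.
- **Case II.** The solution $u$ is as in Theorem 3(ii). Put $w=w_{\{0\}}$ and $L_n=n$. Here a sequence is called planar if $|x_n|\to\infty$.

Put $b(x)=c\sup\{t:u(x,t)\le\frac12\}+U^{-1}(\frac12)$ and $\vartheta=b-w$. By the rough bounds, $|\vartheta|\le L$ for some $L$. In Case II this holds for large $|x|$, and we set $\vartheta=0$ elsewhere.

By Corollary 6.3(iii), every planar sequence has a subsequence along which, locally uniformly,
$$u(x_n+x,\,b(x_n)/c+t)\to U(e\cdot x-ct),\qquad\vartheta(x_n+x)-\vartheta(x_n)\to0.\tag{23}$$

We now correct the phase. Define $\nu_n$, $w_n$ and $u_n$ by
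$$e^{-\lambda(w-L_n)_+}=G*\nu_n,\qquad e^{-\lambda w_n}=G*(e^{-\lambda\vartheta}\nu_n),\qquad u_n=u(\cdot,\cdot+L_n/c).$$
Then $|w_n-(w-L_n)_+|\le L$. For large $n$, the pair $(u_n,w_n)$ satisfies (12), both rough bounds with a fixed $K$, and $d\ge(w_n-L)/2$.

**Claim.** *Fix a large $R$ and put $q=R^{-1/6}$. If $x_n$ is planar and $18R\le w_n(x_n)-L\le20R$, then both bounds $F^\pm(x_n;q,q)$ hold for $(u_n,w_n)$ when $n$ is large.*

To see this, note that $G*\nu_n\le1$, so the $\nu_n$-measure of unit balls is uniformly bounded. Also $G*\nu_n(x_n)$ is bounded below. Hence the probability measures $G(x_n-y)\,d\nu_n(y)/G*\nu_n(x_n)$ are tight around $x_n$. By the second part of (23),
$$w_n(x_n)=w(x_n)-L_n+\vartheta(x_n)+o(1)=b(x_n)-L_n+o(1).$$
The claim now follows from the first part of (23) and Lemma 6.4.

In Case I, the functions $e^{-\lambda(w_n+L_n)}$ are comparable to $e^{-\lambda w}$. They solve $\Delta\phi=\lambda^2\phi$ on sets exhausting $\mathbb R^N$. So, along a subsequence, $w_n+L_n\to w_\mu$ locally uniformly for some $\mu\in\mathcal M$. Since $|w_\mu-w|\le L$, the solution $u$ follows $\mu$.

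If $|\nabla w_\mu(x_0)|$ is close enough to $1$, then $x_0$ is $R$-flat for $w_n$ when $n$ is large. Terminal points form planar sequences for $w$, as in (22). The claim and Proposition 4.2 give $F^\pm(x_0;2C_3R^{-1/6},R^{-1/6})$. Letting $n\to\infty$ shows that $u$ is tuned to $\mu$. Thus $u=u_\mu$.

### 6.5 Injectivity, continuity and travelling fronts

Suppose that $u_\mu=u_{\mu'}$. Then $k=w_\mu-w_{\mu'}$ is bounded. A concave function at bounded distance from a linear one is affine. So a planar sequence for $\mu$ is also planar for $\mu'$, and property 2 gives $k\to0$ along it.

Now translate along a maximizing sequence for $k$ and pass to the limit. By the strong maximum principle for $\lambda^2-\Delta$, the limit of $k$ is identically $\sup k$. Following a ray $-re$, with $e$ in the support of the limit measure, produces a planar sequence along which $k\to\sup k$. Hence $\sup k=0$. By symmetry $k=0$, so $\mu=\mu'$.

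If $\mu_n\to\mu$ in $\mathcal M$, the uniform estimates show that every limit of $u_{\mu_n}$ is tuned to $\mu$. So $u_{\mu_n}\to u_\mu$. Conversely, if $u_{\mu_n}\to u_\mu$, property 1 keeps $w_{\mu_n}(0)$ bounded. Then $(\mu_n)$ is relatively compact in $\mathcal M$, and its only possible limit is $\mu$.

Finally, uniqueness gives $u_\mu(\cdot+y,\cdot+s)=u_{\mu'}$ with $d\mu'=e^{\lambda(cs-y\cdot e)}d\mu$. Taking $y=Vs$ proves the statement about travelling fronts. ∎

## 7. Proof of Theorem 3

(i) If $|w_E(x_n)-ct_n|\to\infty$ along a subsequence, the limit is $0$ or $1$. Otherwise $d_n=\operatorname{dist}(x_n,E)\to\infty$ and, along a subsequence, $w_E(x_n+\cdot)-ct_n\to w_{\mu_0}$ for some $\mu_0\in\mathcal M$. By Theorem 1 and (20), the limit follows $\mu_0$. So it is a front.

Assume (O), and let $\xi_n\in\overline E$ be nearest to $x_n$. The probability measure proportional to $G(x_n-y)\mathbf 1_{E+B_1}(y)\,dy$ gives mass $o(1)$ to $\{|x_n-y|\ge d_n+\sqrt{d_n}\}$. For $y\in E$, condition (O) gives
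$$|x_n-y|^2\ge d_n^2+|y-\xi_n|^2-o(d_n)|y-\xi_n| .$$
So the measure concentrates within distance $o(d_n)$ of $\xi_n$. Hence $\nabla w_E(x_n)-(x_n-\xi_n)/d_n\to0$. Thus $|\nabla w_{\mu_0}(0)|=1$, so $\mu_0$ is a Dirac mass and Corollary 6.3(iii) applies.

(ii) We use Case II of Section 6.4. Fix a large $R$ and put $q=R^{-1/6}$. By the claim, we can fix $n$ so that both bounds $F^\pm(x;q,q)$ hold whenever $18R\le w_n(x)-L\le20R$.

The measure $\nu_n$ has compact support. Hence, as $r\to\infty$, uniformly in $e\in S^{N-1}$,
$$\nabla w_n(re)\to e,\qquad w_n(re)-g(re)\to-\frac1\lambda\log\int e^{\lambda(e\cdot y-\vartheta(y))}d\nu_n(y).$$
All sufficiently distant points $x$ are therefore $R$-flat. Proposition 4.2 gives $F^\pm(x;2C_3q,q)$ at these points. In particular $|b-L_n-w_n|\le Cq$ there.

Since $R$ is arbitrary, $b(re)-g(re)$ converges uniformly as $r\to\infty$. So there is a continuous function $s$ with
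$$b(re)=r+\tfrac{N-1}{2\lambda}\log(r/c)+s(e)+o(1).$$
On any strip $|w-ct|\le C$ we have $|x|/(ct)\to1$. There the fine bounds give the stated convergence of $u$ and of its free boundary. Outside a wide strip, Theorem 1 applies.

To see that $s$ is Lipschitz we use reflection, as in [J]. Let the datum be supported in $B_M$. If $|x'|^2-|x|^2\ge2M|x-x'|$, then $B_M$ lies on the same side of the bisector of $[x,x']$ as $x$. Comparing $u$ with its reflection gives $u(x,\cdot)\ge u(x',\cdot)$, so $b(x)\le b(x')$.

Take $x=re$ and $x'=(r+k)e'$ with $k>M|e-e'|$, and let $r\to\infty$. This gives $s(e)\le s(e')+k$. So $s$ is $M$-Lipschitz. ∎

## 8. Proof of Theorem 4

Let $u$ solve (1) in $\mathbb R^N$ with datum $u_0(\varepsilon x)$, and fix $M>\max(1,\sup u_0)$.

*Generation of the layer.* Where it is positive, $v=u^m$ satisfies
$$v_t=mv^{1-1/m}\Delta v+F(v),\qquad F(v)=mv^{1-1/m}f(v^{1/m}).$$
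For large $k$ we have $|F(v)-\alpha(v-a^m)|\le\alpha k(v-a^m)^2$ on $[0,M^m]$. The function $\zeta=u_0^m-a^m$ has bounded first and second derivatives, because $|\nabla u_0|^2\le Cu_0$.

For $p>-1/k$ let $H(p)=p/(1+kp)$, and put $H=-\infty$ otherwise. Then $H(p)\le p$ and $pH'=H-kH^2$. Define
$$p_\pm=\pm e^{\alpha t}\zeta(\varepsilon x)-C'\varepsilon^2e^{2\alpha t},\qquad\underline v=\max\big(a^m+H(p_+),0\big),\qquad\overline v=\min\big(a^m-H(p_-),M^m\big).$$
Where $\underline v>0$ we have $|H''|\le CH'$, and hence
$$\underline v_t-F(\underline v)\le-\alpha C'\varepsilon^2e^{2\alpha t}H',\qquad|\Delta\underline v|\le C\varepsilon^2e^{2\alpha t}H'.$$
So $\underline v^{1/m}$ is a subsolution for large $C'$. In the same way $\overline v^{1/m}$ is a supersolution. They enclose the initial datum.

At time $t_\varepsilon=\alpha^{-1}|\log\varepsilon|$ we have $p_\pm=\pm\zeta(\varepsilon x)/\varepsilon-C'$. Since $\nabla u_0\ne0$ on $\{u_0=a\}$, there are fixed $\theta'<a<\theta$ such that:

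- $u(\cdot,t_\varepsilon)\ge\theta$ at points of $\varepsilon^{-1}\Omega_0$ at distance at least $C$ from its boundary;
- $u(\cdot,t_\varepsilon)\le\theta'$ at points at distance at least $C$ from $\varepsilon^{-1}\Omega_0$.

*Propagation.* Apply Theorem 1, with background $\theta'$, from time $t_\varepsilon$. Take for $E$ the set of points of $\varepsilon^{-1}\Omega_0$ whose distance to its boundary exceeds a large fixed constant. As $\partial\Omega_0$ is $C^2$, we have $\varepsilon^{-1}\Omega_0\subset E+B_C$. The maximum principle then gives $w_E(x)=\varepsilon^{-1}d^\varepsilon(\varepsilon x)+O(1)$. This proves the two estimates for $u(x/\varepsilon,t/\varepsilon)$.

The inclusion follows from (8) at points far from $E$, and from the first estimate on $E$ at the other points.

*The boundary condition.* On bounded sets, $d^\varepsilon\to\operatorname{dist}(\cdot,\Omega_0)$ uniformly. Choose a fixed neighbourhood of $\partial\Omega$ at positive distance from $\operatorname{supp}u_0$ and from $\Omega_0+B_{cT}$.

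By Lemma 2.2(ii), the support of $u$ moves at bounded speed. So $u(x/\varepsilon,t/\varepsilon)$ vanishes in this neighbourhood for $t\le t^\varepsilon+C\varepsilon$. From then until time $T$, it is as small there as we wish, by the estimate just proved. By the last assertion of Lemma 2.2(ii), it remains zero near $\partial\Omega$. It therefore solves the Neumann problem, and equals $u^\varepsilon$ by uniqueness. ∎
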